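# Piercing intersecting convex sets in space with few lines

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that if every member of one family of convex sets in $\mathbb R^3$ meets every member of another, then one of the two families can be pierced by a bounded number of lines. This solves a problem of Martínez-Sandoval, Roldán-Pensado and Rubin. We also prove that a family of convex sets in $\mathbb R^3$ with no $p$ pairwise disjoint members can be pierced by $p^{O(1)}$ lines, and we prove a fractional version with polynomial bounds. The usual route to such piercing theorems uses weak $\varepsilon$-nets, which do not exist for lines by a theorem of Cheong, Goaoc and Holmsen. We show instead that any counterexample must be organized around a doubly ruled quadric, and we find the lines there.

## 1. Introduction

Families are finite and may contain repeated members. All convex sets are nonempty. For a family $\mathcal F$ of convex sets in $\mathbb R^3$, let $\tau(\mathcal F)$ be the least number of **lines** whose union meets every member. Let $\nu(\mathcal F)$ be the largest number of pairwise disjoint members. Two families *cross-intersect* if every member of one meets every member of the other.

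Martínez-Sandoval, Roldán-Pensado and Rubin [MRR] asked whether one of any two cross-intersecting families in $\mathbb R^3$ can be pierced by $O(1)$ lines. The weaker question of whether some line meets a constant fraction of one family, and its analogue for a single pairwise intersecting family, were highlighted by Bárány and Kalai [BK, Section 8]. The previously known results are the following.

* Bárány [B] answered the weaker question for cylinders.
* Bárány, Dillon, Pálvölgyi and Varga [BDPV] found a transversal line when each of the two families lies in parallel planes.
* Rubin [R] proved that some line meets a constant fraction of any pairwise intersecting family. The constant-fraction statement for two families is left there as a conjecture.

The Alon–Kleitman method [AK] passes from a constant fraction to a bounded transversal by means of weak $\varepsilon$-nets. Cheong, Goaoc and Holmsen [CGH] showed that these do not exist for lines in $\mathbb R^3$. To our knowledge, no constant bound on $\tau$ was known even for pairwise intersecting families.

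We prove three theorems, in which $C$ denotes an absolute constant.

**Theorem A.** *If $\mathcal A$ and $\mathcal B$ are cross-intersecting families of convex sets in $\mathbb R^3$, then $\min\{\tau(\mathcal A),\tau(\mathcal B)\}\le C$.*

**Theorem B.** *Every family $\mathcal F$ of convex sets in $\mathbb R^3$ satisfies $\tau(\mathcal F)\le C\,\nu(\mathcal F)^C$.*

**Theorem C.** *Let $\mathcal A,\mathcal B$ be nonempty families of convex sets in $\mathbb R^3$, and let $\varepsilon>0$. If at least $\varepsilon|\mathcal A||\mathcal B|$ of the pairs in $\mathcal A\times\mathcal B$ intersect, then some line meets at least an $\varepsilon^C/C$ fraction of $\mathcal A$ or of $\mathcal B$.*

Theorem A solves the problem of [MRR]. Each of the three theorems implies Rubin's theorem. The proofs use a limiting argument, and we do not compute $C$.

**Outline.** Sections 2–5 study two families that are far from being pierced by a line, and that continue to intersect when we pass to large subfamilies. We arrange them in a grid and choose a segment, the *core*, inside each set. We show that no plane separates the cores of one family from those of the other, but that a doubly ruled quadric does. Sections 6 and 7 deduce the theorems from the sign patterns of the tangent planes of this quadric.

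The idea of studying planes that cross the vertical segments between two cores appears in [R]. The quadric is suggested by the construction in [CGH].

## 2. Large families

We may assume that all sets are *bodies*, that is, compact and convex with nonempty interior. Indeed, first replace each set by the convex hull of finitely many of its points, chosen to witness all intersecting pairs and all subfamilies with a transversal line. Then add a sufficiently small ball to each set. By compactness, the intersecting pairs and the subfamilies with a transversal line are unchanged.

A *submeasure* on a finite family is a nonnegative, monotone, subadditive function on its subfamilies that vanishes on the empty family. Both $\tau$ and cardinality are submeasures.

**Standing setting.** We are given a sequence of families of bodies, indexed by $n$, with submeasures $\mu=\mu_n$ such that
$$\sup_{\text{lines }\ell}\ \mu_n\{K:K\cap\ell\ne\emptyset\}\longrightarrow0 .$$
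Fix a nonprincipal ultrafilter on $\mathbb N$. All objects, including subfamilies, lines and real numbers, may depend on $n$. Assertions are meant for a set of indices $n$ in the ultrafilter, and limits are taken along it. Constants and bounds are independent of $n$.

A subfamily $\mathcal G$ is *large* if $\lim\mu(\mathcal G)\in(0,\infty]$, and *small* otherwise. We use three facts repeatedly.

1. A union of boundedly many small families is small.
2. The members meeting a given line form a small family. In particular, a single member forms a small family.
3. A linearly ordered large family splits into a large initial segment and a large final segment.

For the third fact, take a constant $c>0$ with $\mu(\mathcal G)\ge3c$, and take the shortest initial segment with $\mu\ge c$.

For counting measure, the next lemma is the density theorem for semialgebraic relations [APPRS, FGLNP]. We prove it for submeasures by adapting the same-type argument of Bárány and Valtr [BV].

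**Lemma 1.** *Let $\mathcal F_1,\dots,\mathcal F_s$ be large, and give each $K\in\mathcal F_i$ a label $z_i(K)\in\mathbb R^d$. Let $S\subset(\mathbb R^d)^s$ be semialgebraic, with $s$, $d$ and the complexity of $S$ bounded. Then there are large subfamilies $\mathcal F_i'\subset\mathcal F_i$ such that either all or none of the label tuples from $\mathcal F_1'\times\dots\times\mathcal F_s'$ lie in $S$.*

We call this operation *homogenizing* the relation $S$.

*Proof.* We use induction on $s$, the case $s=0$ being trivial. It suffices to make the sign of one polynomial $P$ of bounded degree constant. Replacing $z_s$ by a vector of monomials, we may assume that $P$ is affine in $z_s$.

Take an affine subspace of least dimension $D$ that contains the labels of a large subfamily of $\mathcal F_s$. Pass to this subfamily and identify the subspace with $\mathbb R^D$. If $D=0$, apply induction. Otherwise, the members with labels in any given hyperplane form a small family.

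We claim that for any large $\mathcal G_1,\dots,\mathcal G_D\subset\mathcal F_s$, some hyperplane has a large part of every $\mathcal G_i$ on each open side. Fix $n$. For $\delta>0$ and $f$ in the unit sphere $S^D$ of affine functions on $\mathbb R^D$, put
$$g_i(f)=\frac1\delta\int_0^\delta\mu\{K\in\mathcal G_i:f(z_s(K))>t\}\,dt .$$
These functions are continuous. The Borsuk–Ulam theorem gives $f_\delta$ with $g_i(f_\delta)=g_i(-f_\delta)$ for all $i$. Within each $\mathcal G_i$ we therefore have $\mu\{f_\delta>\delta\}\le\mu\{f_\delta<0\}$. A limit point $f$ as $\delta\to0$ satisfies $\mu\{f>0\}\le\mu\{f\le0\}$, so $\mu\{f\le0\}\ge\mu(\mathcal G_i)/2$. The same holds for $-f$. Thus $f$ is nonconstant, and the claim follows because the part $\{f=0\}$ is small.

Now start with $\mathcal G_0=\dots=\mathcal G_D=\mathcal F_s$. For each partition of $\{0,\dots,D\}$ into two nonempty parts, apply the claim to the current $\mathcal G_1,\dots,\mathcal G_D$. Choose an open side containing a large part of $\mathcal G_0$. Restrict the families indexed by the part containing $0$ to this side, and the others to the opposite side.

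Let $U_i$ be the intersection of the half-spaces chosen for index $i$. No hyperplane meets all the $U_i$, because $D+1$ points in a hyperplane have a Radon partition. Hence every affine function has constant sign on some $U_i$.

For each $i$ and each $\sigma\in\{-,0,+\}$, the statement "$P(z_1,\dots,z_{s-1},\cdot)$ has sign $\sigma$ throughout $U_i$" is semialgebraic of bounded complexity, by quantifier elimination. Homogenize all these statements by induction. One of them then holds for all tuples, and we take $\mathcal F'_s=\mathcal G_i$ for the corresponding $i$. ∎

A *pair* $(\mathcal A,\mathcal B)$ consists of two large families that are disjoint as indexed families. A *subpair* consists of large subfamilies of $\mathcal A$ and $\mathcal B$. We write $K$ for members of $\mathcal A$ and $L$ for members of $\mathcal B$, and call $K,L$ *partners* if $K\cap L\neq\emptyset$.

A pair is **entangled** if every subpair contains partners. Every subpair is then entangled too. Moreover, for any large $\mathcal B'\subset\mathcal B$, the members of $\mathcal A$ without a partner in $\mathcal B'$ form a small family, and symmetrically.

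In Sections 3–5 we work with an entangled pair.

## 3. Grids and cores

Let $\pi(x,y,z)=(x,y)$, and put $D(K,L)=\pi K\cap\pi L$.

**Lemma 2.** *Given a line $m\subset\mathbb R^2$, every pair has a subpair for which all the sets $D(K,L)$ lie on the same open side of $m$.*

*Proof.* If a large subfamily of either family has projections missing $m$, keep a large part of it lying on one side. Otherwise we may assume that every projection meets $m$, in a compact interval. Homogenize the relative position of the intervals $\pi K\cap m$ and $\pi L\cap m$.

Suppose these always intersect. Then the smallest right endpoint among all the intervals belongs to every interval of the other family. A vertical line would meet a large family, which is impossible.

So some point of $m$ strictly separates the two families of intervals. Choose affine coordinates with this point as origin and $m=\{x=0\}$, with the intervals of $\mathcal A$ below the origin. Separating each projection from the origin gives numbers $s_K,s_L$ with
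$$\pi K\subset\{y<s_Kx\},\qquad \pi L\subset\{y>s_Lx\}.$$
Thus $(s_K-s_L)x>0$ on $D(K,L)$. Homogenize the sign of $s_K-s_L$. ∎

For a constant $N$, an *$N$-grid* consists of large families $\mathcal A_0,\dots,\mathcal A_{N+1}\subset\mathcal A$ (the *rows*), large families $\mathcal B_0,\dots,\mathcal B_{N+1}\subset\mathcal B$ (the *columns*), numbers $x_0<\dots<x_N$, and affine functions $w_0,\dots,w_N$ of $x$. We require the following, omitting inequalities whose terms are undefined.

* For $K\in\mathcal A_i$ and $L\in\mathcal B_j$,
$$D(K,L)\subset\{x_{j-1}<x<x_j,\ \ w_{i-1}(x)<y<w_i(x)\}.$$
* Over $[x_0,x_N]$ we have $w_0<\dots<w_N$, and the projection of every $K\in\mathcal A_i$ lies strictly between the graphs of $w_{i-1}$ and $w_i$.

**Lemma 3.** *After passing to a subpair and possibly exchanging $\mathcal A$ and $\mathcal B$, every subpair contains an $N$-grid for every constant $N$.*

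*Proof.* Say that two subfamilies are *left of $t$* if all their sets $D(K,L)$ lie in $\{x<t\}$, and define *right of $t$* similarly. A *column split* consists of subpairs $(\mathcal A',\mathcal B^-)$ and $(\mathcal A',\mathcal B^+)$ that are respectively left and right of some $t$. A *row split* is defined with the roles of the families exchanged.

*Every entangled pair has a split of one of these kinds.* Let $u(t)$ be the maximum of $\min\{\mu(\mathcal A'),\mu(\mathcal B')\}$ over subfamilies left of $t$. Define $v(t)$ similarly for the right. There is a constant $c>0$ with $\max\{u(t),v(t)\}\ge c$ for all $t$, since otherwise a choice of $t$ depending on $n$ would contradict Lemma 2.

By entanglement, $u(t)<c$ far to the left and $v(t)<c$ far to the right. Hence $t^*=\inf\{t:u(t)\ge c\}$ is finite. There are finitely many subfamilies for each $n$. So one subpair has all its sets $D(K,L)$ in $\{x\le t^*\}$, and another has them in $\{x\ge t^*\}$. Lemma 2 and entanglement now give subpairs $(\mathcal A^-,\mathcal B^-)$ left of $t^*$ and $(\mathcal A^+,\mathcal B^+)$ right of $t^*$. Apply Lemma 2 to $(\mathcal A^-,\mathcal B^+)$. If the resulting subpair is right of $t^*$, we obtain a column split. If it is left of $t^*$, we obtain a row split.

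If some subpair has no column split, then all its subpairs have row splits. In that case pass to it and exchange the families. We may therefore assume that every subpair has a column split.

*Constructing the grid.* By repeated column splitting, any subpair contains one large $\mathcal A'$ and $2^{N+1}(N+2)$ large columns whose sets $D(K,L)$, for $K\in\mathcal A'$, lie in consecutive strips bounded by lines $x=\text{const}$.

Let $x=t$ be the middle dividing line. After discarding a small family, each $K\in\mathcal A'$ has partners on both sides, so $\pi K$ meets this line in an interval. Order these intervals by their lower endpoints and cut the order into two large parts, at a value $y_0$. Discard the members whose projections contain $(t,y_0)$. This leaves large families $\mathcal A^-,\mathcal A^+$ with
$$\pi K\subset\{y-y_0<s_K(x-t)\}\quad(K\in\mathcal A^-),$$
$$\pi K'\subset\{y-y_0>s_{K'}(x-t)\}\quad(K'\in\mathcal A^+),$$
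for suitable slopes. Homogenize the order of $s_K$ and $s_{K'}$. A line of intermediate slope through $(t,y_0)$ then strictly separates the projections of $\mathcal A^-$ from those of $\mathcal A^+$, either over $x\ge t$ or over $x\le t$. Keep the half of the columns on that side.

Perform this step $N+1$ times, always splitting the upper family. We obtain $N+2$ rows, $N+2$ columns, and the functions $w_0,\dots,w_N$. Every row has a member with partners in both extreme columns. Its projection spans $[x_0,x_N]$, which forces $w_{i-1}<w_i$ there. ∎

**Cores.** Take a $1$-grid and discard the members of $\mathcal A_1,\mathcal B_1$ that lack a partner in an extreme column or row. Each $K\in\mathcal A_1$ then contains a segment $Q_K$ whose projection runs from $x<x_0$ to $x>x_1$. Each $L\in\mathcal B_1$ contains a segment $R_L$ whose projection stays in $x_0<x<x_1$ and runs from below $w_0$ to above $w_1$. Call these segments *cores*. Perturb them inside the bodies so that all coordinates of their endpoints are algebraically independent over $\mathbb Q$. In particular, their lines are pairwise skew.

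From now on, $(\mathcal A,\mathcal B)$ denotes this subpair. For every $K,L$, the projections of the cores cross. Let
$$q(K,L)\in Q_K,\qquad r(K,L)\in R_L$$
be the points over the crossing. Call the vertical segment between them the *connector* of $K,L$. By homogenizing, and reflecting if necessary, we may assume that $q(K,L)$ is always below $r(K,L)$.

The crossing lies in $D(K,L)$. Consider any subsequent $N$-grid, and its trapezoid $\Omega=\{x_0\le x\le x_N,\ w_0\le y\le w_N\}$. For $1\le i,j\le N$, the projected cores of $\mathcal A_i$ cross $\Omega$ from left to right between $w_{i-1}$ and $w_i$. Those of $\mathcal B_j$ cross it from bottom to top between $x_{j-1}$ and $x_j$. In particular, the crossings occur along each core in the order of the rows or columns.

Put
$$J(K,L)=\operatorname{conv}\big((K\cap L)\cup\{q(K,L),r(K,L)\}\big).$$

**Lemma 4.** *Let $\psi$ be a nonzero affine function on $\mathbb R^3$. Every subpair has a further subpair such that $\psi$ is positive on all its sets $J(K,L)$, or negative on all of them. In particular, no plane meets all the connectors of a subpair.*

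*Proof.* We first show:

$(*)$ If $\psi(q(K,L))\le0$ throughout a subpair, then $\psi<0$ on all the sets $K\cap L$ of some further subpair.

A grid provides a vertical plane $P$ and subpairs $(\mathcal A',\mathcal B^-)$, $(\mathcal A',\mathcal B^+)$ whose sets $J(K,L)$ lie on opposite open sides of $P$. Since $\psi$ takes nonpositive values on both sides, $\{\psi=0\}\ne P$. Thus $P\cap\{\psi=0\}$ is a line or is empty. Discard the members of $\mathcal A'$ that meet it.

For each remaining $K$, the core crosses $P$ at a point where $\psi\le0$. Hence $\psi<0$ on $K\cap P$. The convex set $K\cap\{\psi\ge0\}$ therefore lies on one side of $P$. Keep a large family for which this side is the same, together with the column on the other side. This proves $(*)$.

The same argument applies to $-\psi$. Using two rows in place of two columns, it also applies to $r$ in place of $q$.

Now homogenize the signs of $\psi(q)$ and $\psi(r)$. Unless these signs are equal and nonzero, two applications of $(*)$ give a subpair on whose sets $K\cap L$ the function $\psi$ is both negative and positive. This contradicts entanglement. So the signs are equal and nonzero, and one application of $(*)$ finishes the proof. ∎

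## 4. A separating quadric

We evaluate a quadratic form on $\mathbb R^4$ at $p\in\mathbb R^3$ by using the vector $(1,p)$.

**Proposition 5.** *There are a quadratic form $F$ of signature $(2,2)$ and a subpair on which*
$$F(q(K,L))<0<F(r(K,L)).$$

*Proof.* Take an $N$-grid with $N$ a sufficiently large constant, and use rows $1,\dots,63$ and columns $1,\dots,N$. For a choice of one representative from each row and column, write $Q_i,R_j,q_{ij},r_{ij}$ for the cores and the endpoints of the connectors.

Let $V_j\subset\mathbb R^4$ be the two-dimensional subspace corresponding to the line of $R_j$. For distinct $a,b,c$, skewness gives $\mathbb R^4=V_a\oplus V_b$ and
$$V_c=\{u+M_cu:u\in V_a\}$$
for an isomorphism $M_c:V_a\to V_b$. Define
$$F_{abc}(u+v)=\det(M_cu,v)\qquad(u\in V_a,\ v\in V_b),$$
where the determinant is taken in the basis of $V_b$ given by the endpoints of $R_b$, ordered from bottom to top in the projection. This form has signature $(2,2)$. It defines the unique quadric containing the three lines, so permuting $a,b,c$ multiplies it by a nonzero scalar. By algebraic independence, it does not vanish at $q_{ij}$ or $r_{ij}$ when $j\notin\{a,b,c\}$.

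Label each set by the endpoints of its core, and homogenize the following:

(i) whether the connector $q_{ij}r_{ij}$ meets the plane spanned by $R_a$ and $r_{i'b}$, for $i\ne i'$ and distinct $a,b,j$;

(ii) the signs of $F_{abc}(q_{ij})$ and $F_{abc}(r_{ij})$, for distinct $a,b,c,j$.

Then fix representatives. The answer in (i) is always *no*. Otherwise a fixed plane would meet every connector of $(\mathcal A_i,\mathcal B_j)$, contrary to Lemma 4. By (ii), it suffices to find one instance with $a,b,c,j$ distinct and $F_{abc}(q_{ij})F_{abc}(r_{ij})<0$.

For $1\le t\le21$, let $R_j^t$ be the segment from $r_{3t-2,j}$ to $r_{3t,j}$. These are disjoint segments occurring in order along $R_j$. For $a<b<c$, the projection of the tetrahedron
$$T=\operatorname{conv}(R_a^t\cup R_c^t)$$
contains $\pi R_b^t$. So $R_b^t$ meets $T$, lies above $T$, or lies below $T$.

By Ramsey's theorem, we can select seven columns, renumbered $1,\dots,7$, with two properties. For each $t$, the same alternative holds for all triples. For each $i$, the sign of $F_{abc}(r_{id})$ depends only on the relative order of the distinct indices $a,b,c,d$.

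*Step 1: $R_b^t$ always meets $T$.* Put $i=3t-1$.

Suppose that $R_b^t$ lies above $T$. Then a nonvertical facet plane $\Pi$ of $T$ has $r_{ib}$ strictly above it and $T$ weakly below it. The points $q_{ia},q_{ic}$ are below $r_{ia},r_{ic}\in T$, so they are below $\Pi$. Hence $q_{ib}$ is below $\Pi$, and the connector $q_{ib}r_{ib}$ meets $\Pi$. But $\Pi$ is spanned by one of $R_a^t,R_c^t$ and an endpoint of the other. This contradicts (i).

Suppose that the alternative is "below" for all triples. The segments $\pi R_1^t,\pi R_2^t$ lie strictly on one side of the line of $\pi R_3$, and $\pi R_4^t$ lies on the other. Choose the nonvertical plane $\Pi\supset R_3$ that has $R_1^t\cup R_2^t$ weakly above it and contains an endpoint $p$ of one of these two segments. Let $a\in\{1,2\}$ index the other segment.

The part of $\Omega$ between $\pi Q_{3t-2}$ and $\pi Q_{3t}$ is convex, so the projection of the segment $pr_{i4}$ crosses $\pi R_3^t$. By assumption, this segment passes above $R_3^t$. Thus $r_{i4}$ is above $\Pi$. By (i), both $q_{ia}$ and $q_{i4}$ are above $\Pi$, and hence so is $q_{i3}$. But $q_{i3}$ is below $r_{i3}\in\Pi$, a contradiction.

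Every point of $T$ lies on a segment from $R_a^t$ to $R_c^t$. Consequently, for each $t$, any three of $R_1^t,\dots,R_7^t$ have a transversal line.

*Step 2: antisymmetry.* Fix distinct $a,b,c,d$. We claim that
$$\operatorname{sign}F_{abc}(r_{3t-1,d})=-\operatorname{sign}F_{abd}(r_{3t-1,c})\tag{1}$$
for all but at most six values $t\in\{2,\dots,20\}$.

The transversals to the lines of $R_a,R_b,R_d$ define a projective bijection from the line of $R_d$ to that of $R_a$. By Step 1, for every $t$ it sends some point of $R_d^t$ into $R_a^t$. Using these points for $t-1,t,t+1$, we see that it sends all of $R_d^t$ into
$$S_t=\operatorname{conv}(R_a^{t-1}\cup R_a^{t+1}).$$
Thus $(1,r_{3t-1,d})=u+M_du$, where $u\in V_a$ represents a point of $S_t$. Likewise $(1,r_{3t-1,c})=u'+M_cu'$, where $u'$ represents a point of $S_t$.

Let $G(u)=\det(M_cu,M_du)$. The two values in (1) are $G(u)$ and $-G(u')$. The nonzero binary quadratic form $G$ has at most two projective zeros, and each lies in at most three of the segments $S_t$. For every other $t$, the sign of $G$ is constant on $S_t$. This proves (1).

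*Step 3: alternation.* For $c\in\{2,4,6\}$, let $a<b$ be the other two elements of this set. Among the 19 values of $t$, some value satisfies (1) with $d=c-1$ for all three choices of $c$. Put $i=3t-1$. Then
$$\operatorname{sign}F_{abc}(r_{i,c-1})=-\operatorname{sign}F_{a,b,c-1}(r_{ic})=-\operatorname{sign}F_{abc}(r_{i,c+1}).$$
The second equality holds because $(a,b,c-1,c)$ and $(a,b,c,c+1)$ have the same relative order.

It follows that $F_{246}$ alternates in sign on $r_{i1},r_{i3},r_{i5},r_{i7}$. It cannot alternate on $q_{i1},q_{i3},q_{i5},q_{i7}$, since these points lie in order on a line and $F_{246}$ has degree two. So it has opposite signs at the ends of one of these four connectors. Take $F=\pm F_{246}$ and the corresponding subpair $(\mathcal A_i,\mathcal B_j)$. ∎

## 5. Coordinates on the quadric

Write $F=WZ-XY$, where $W,X,Y,Z$ are linearly independent affine functions on $\mathbb R^3$. For real $a,b$, put
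$$\varphi_{a,b}=Z-bX-aY+abW.$$
The equations $\varphi_{a,b}=0$ describe tangent planes of the quadric. Where $W>0$, put $\xi=X/W$, $\eta=Y/W$ and $h=F/W^2$. Then
$$\varphi_{a,b}/W=h+(\xi-a)(\eta-b).\tag{2}$$

**Proposition 6.** *The functions $W,X,Y,Z$ can be chosen so that there are numbers $a_0<\dots<a_4$ and $b_0<\dots<b_4$, and large families $\mathcal A_0,\dots,\mathcal A_3\subset\mathcal A$ and $\mathcal B_0,\dots,\mathcal B_3\subset\mathcal B$, with the following properties.*

**(P1)** *Let $K\in\mathcal A_i$ and $L\in\mathcal B_j$. On $J(K,L)$ we have $W>0$, $\xi\in(a_j,a_{j+1})$ and $\eta\in(b_i,b_{i+1})$. Moreover, on $J(K,L)$,*
$$\operatorname{sign}\varphi_{a,b}=\operatorname{sign}\big((\xi-a)(\eta-b)\big)$$
*whenever $a\notin(a_j,a_{j+1})$ and $b\notin(b_i,b_{i+1})$.*

**(P2)** *For each $K\in\bigcup\mathcal A_i$, we have $F<0$ on $\operatorname{conv}\{q(K,L):L\in\bigcup\mathcal B_j\}$. For each $L\in\bigcup\mathcal B_j$, we have $F>0$ on $\operatorname{conv}\{r(K,L):K\in\bigcup\mathcal A_i\}$.*

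*Proof.* Start with the subpair of Proposition 5. The function $F$ has at most two zeros on each core. In a $3$-grid, each $Q_K$ therefore has no zero over one of the three inner column strips. Keep a large family for which this strip is the same, together with that column. Repeat with rows for the cores $R_L$. This gives (P2) for all further subfamilies.

By Lemma 4, and negating all four functions if necessary, we may also assume that $W>0$ on every $J(K,L)$.

Each connector contains exactly one zero of $F$. Let $\alpha(K,L)$ and $\beta(K,L)$ be the values of $\xi$ and $\eta$ there. By (2), the sign of $\varphi_{a,b}$ at this point is the sign of $(\alpha-a)(\beta-b)$.

Take a sufficiently large grid, and write $\alpha_{ij},\beta_{ij}$ for the values on representatives. Homogenize the signs of $\alpha_{ij}-\alpha_{i'j'}$ and $\beta_{ij}-\beta_{i'j'}$ for $i\ne i'$ and $j\ne j'$, and then fix representatives. None of these signs is zero, since otherwise a fixed plane would meet every connector of $(\mathcal A_i,\mathcal B_j)$.

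By the product Ramsey theorem, there are nine rows and nine columns, renumbered $1,\dots,9$, such that the signs of
$$\alpha_{ij}-\alpha_{i'j'}\quad\text{and}\quad\alpha_{ij'}-\alpha_{i'j}\qquad(i<i',\ j<j')$$
do not depend on the indices, and likewise for $\beta$. If the two signs agree, the comparisons are determined by the order of the rows, and we say that *rows govern* $\alpha$. If they differ, the comparisons are determined by the order of the columns, and *columns govern* $\alpha$. (This is the lexicographic Ramsey argument; compare [FG].)

Keep the representatives with odd indices fixed. The five values $\alpha_{11},\alpha_{33},\dots,\alpha_{99}$ are strictly monotone. Let $i,j$ be even, $K\in\mathcal A_i$ and $L\in\mathcal B_j$. By homogeneity, $\alpha(K,L)$ lies strictly between $\alpha_{k-1,k-1}$ and $\alpha_{k+1,k+1}$, where $k=i$ if rows govern $\alpha$ and $k=j$ if columns do. The same holds for $\beta$.

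Suppose that rows govern both functions. Then $(\alpha-\alpha_{33})(\beta-\beta_{55})$ alternates in sign over rows $2,4,6$ of column $2$. Apply Lemma 4 to $\varphi_{\alpha_{33},\beta_{55}}$ in these three cells successively. This affine function then alternates in sign at three points in order on a core $R_L$, which is impossible. Similarly, columns cannot govern both functions.

After exchanging $X$ and $Y$ if necessary, columns govern $\alpha$ and rows govern $\beta$. Let the $a_j$ and the $b_i$ be the odd diagonal values of $\alpha$ and $\beta$ in increasing order, and renumber the four even columns and rows accordingly. Apply Lemma 4 successively in all sixteen cells. For $K\in\mathcal A_i$ and $L\in\mathcal B_j$ we obtain, on $J(K,L)$,
$$\varphi_{a_j,b_i}>0,\quad\varphi_{a_{j+1},b_{i+1}}>0,\quad\varphi_{a_j,b_{i+1}}<0,\quad\varphi_{a_{j+1},b_i}<0 .$$
Subtracting these inequalities in pairs and using (2) gives $a_j<\xi<a_{j+1}$ and $b_i<\eta<b_{i+1}$. Moving $(a,b)$ outward from a corner of this rectangle preserves the sign of $(\xi-a)(\eta-b)$ and increases its absolute value. By (2), this proves (P1). ∎

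## 6. Proof of Theorem B

We use the following consequence of separation. If affine functions $f,g$ have no common zero on a body $K$, then some linear combination of $f$ and $g$ is positive on $K$. In particular, if $(f,g)(K)$ meets all four closed quadrants, then $f$ and $g$ have a common zero on $K$.

**Lemma 7.** *In Proposition 6, after discarding a small family, every member of $\mathcal A_0$ is disjoint from every member of $\mathcal A_1$.*

*Proof.* For $k\ne k'$, each set $\{\varphi_{a_k,b_l}=\varphi_{a_{k'},b_{l'}}=0\}$ is a line or is empty. Discard the members that meet any of these sets.

Let $K\in\mathcal A_i$ and $k\in\{1,2,3\}$. Call $\varphi_{a_k,b_i}$ and $-\varphi_{a_k,b_{i+1}}$ the two functions of *level $k$*. By (P1), at $q(K,L)$ with $L\in\mathcal B_j$, both are positive if $j\ge k$ and both are negative if $j<k$.

Given $p\in K$, call $k$ *exceptional* if the two functions of level $k$ do not have the same nonzero sign at $p$. Suppose that $k<k'$ are both exceptional. Choose $f$ of level $k$ with $f(p)\le0$, and $g$ of level $k'$ with $g(p)\ge0$. Columns $0,k,3$ supply points of $K$ at which $(f,g)$ has signs $(-,-)$, $(+,-)$, $(+,+)$. Together with $p$, these points cover all four closed quadrants. So $K$ meets $\{f=g=0\}$, a contradiction. Hence at most one level is exceptional.

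Now let $p\in K\cap K'$ with $K\in\mathcal A_0$ and $K'\in\mathcal A_1$. Some level $k$ is exceptional for neither set. The affine function $b\mapsto\varphi_{a_k,b}(p)$ then alternates in sign at $b_0,b_1,b_2$, which is impossible. ∎

*Proof of Theorem B.* We claim that there is a constant $c\in(0,1)$ with the following property. If $\tau(\mathcal F)\ge1/c$, then $\mathcal F$ has subfamilies $\mathcal F_1,\mathcal F_2$ with $\tau(\mathcal F_i)\ge c\,\tau(\mathcal F)$ such that no member of $\mathcal F_1$ meets a member of $\mathcal F_2$.

Otherwise take a counterexample for each $c=1/n$, and put $\mu=\tau/\tau(\mathcal F)$. The standing setting applies. Split $\mathcal F$ into two large families. They are entangled, since we have a sequence of counterexamples. Lemma 7 now gives two large families with no intersections between them, a contradiction.

By induction, $\tau(\mathcal F)\ge c^{-k}$ implies $\nu(\mathcal F)\ge2^k$. Therefore
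$$\tau(\mathcal F)\le c^{-1}\,\nu(\mathcal F)^{\log_2(1/c)}. \qquad ∎$$

## 7. Proofs of Theorems A and C

We keep the notation of Proposition 6 and use only the rows and columns $0,1,2$. After affine changes of $\xi$ and $\eta$, and multiplication of $F$ by a positive number, we may assume that
$$a_1=b_1=0,\qquad a_2=b_2=1.$$
The rulings of the quadric are
$$\Lambda_a=\{X=aW,\ Z=aY\},\qquad\Gamma_b=\{Y=bW,\ Z=bX\}.$$
In this section, a "line" defined by two independent affine equations is allowed to be empty.

**Lemma 8.** *Let $a,b\in[0,1]$.*

1. *If $K\in\mathcal A_i$ misses $\Lambda_a$, then $\varphi_{a,\kappa}<0$ on $K$ for some $\kappa\in(b_i,b_{i+1})$.*
2. *If $L\in\mathcal B_j$ misses $\Gamma_b$, then $\varphi_{\lambda,b}>0$ on $L$ for some $\lambda\in(a_j,a_{j+1})$.*

*Proof.* The common zero set of $\varphi_{a,b_i}$ and $\varphi_{a,b_{i+1}}$ is $\Lambda_a$. So some linear combination of them has no zero on $K$. Take $L_0\in\mathcal B_0$ and $L_2\in\mathcal B_2$. By (P1), the two functions have signs $(-,+)$ at $q(K,L_0)$ and $(+,-)$ at $q(K,L_2)$. The two coefficients must therefore have the same nonzero sign. Thus the combination is a multiple of $\varphi_{a,\kappa}$ with $\kappa\in(b_i,b_{i+1})$.

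The segment from $q(K,L_0)$ to $q(K,L_2)$ lies in $\{W>0\}$ and contains a point with $\xi=a$. At that point $\varphi_{a,\kappa}=Wh<0$, by (2) and (P2). This proves the first assertion. The second follows in the same way from the points $r(K,L)$ in rows $0$ and $2$, between which $h>0$. ∎

Call an entangled pair *rich* if the following holds, and also holds with the families exchanged: for every large $\mathcal B'\subset\mathcal B$, the members of $\mathcal A$ whose partners in $\mathcal B'$ can all be met by one line form a small family. Richness passes to subpairs.

The next proposition assigns a thickness $\delta$ and a line to each set. When two sets intersect, the line of the thinner one meets the thicker one.

**Proposition 9.** *A rich entangled pair has a subpair $(\mathcal A^*,\mathcal B^*)$ whose members $M$ can be assigned numbers $\delta(M)>0$ and lines $\ell(M)$ such that, for all partners $K\in\mathcal A^*$ and $L\in\mathcal B^*$:*

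* *if $\delta(L)\le\delta(K)$, then $\ell(L)$ meets $K$;*
* *if $\delta(K)\le\delta(L)$, then $\ell(K)$ meets $L$.*

*Proof.* Let $\mathcal A^*$ consist of those $K\in\mathcal A_1$ that miss $\Lambda_0$ and $\Lambda_1$, and whose partners in $\mathcal B_j$ have no transversal line, for each $j\in\{0,2\}$. Define $\mathcal B^*\subset\mathcal B_1$ symmetrically, using $\Gamma_0,\Gamma_1,\mathcal A_0,\mathcal A_2$. Both families are large.

By Lemma 8, choose numbers $\kappa_0,\kappa_1\in(0,1)$ for each $K\in\mathcal A^*$, and $\lambda_0,\lambda_1\in(0,1)$ for each $L\in\mathcal B^*$, such that
$$\varphi_{0,\kappa_0},\ \varphi_{1,\kappa_1}<0\ \text{ on }K,\qquad\varphi_{\lambda_0,0},\ \varphi_{\lambda_1,1}>0\ \text{ on }L.\tag{3}$$
Put $\rho(t)=t/(1-t)$, and define
$$\delta(K)=\frac{\rho(\kappa_0)}{\rho(\kappa_1)},\qquad\ell(K)=\{\varphi_{0,\kappa_0}=\varphi_{1,\kappa_1}=0\},$$
$$\delta(L)=\frac{\rho(\lambda_1)}{\rho(\lambda_0)},\qquad\ell(L)=\{\varphi_{\lambda_0,0}=\varphi_{\lambda_1,1}=0\}.$$

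The substitution $(W,X,Y,Z)\mapsto(W,Y,W-X,Y-Z)$ replaces $F$ by $-F$ and $\varphi_{a,b}$ by $-\varphi_{1-b,a}$. It exchanges the roles of rows and columns in (P1), (P2) and (3), and it preserves $\delta$ and $\ell$. So it suffices to prove the first implication.

Let $p\in K\cap L$, and suppose that $\delta(L)\le\delta(K)$. Put
$$f=\frac{\varphi_{\lambda_0,0}}{1-\lambda_0}=\varphi_{0,0}+\rho(\lambda_0)\varphi_{1,0},\qquad g=\frac{\varphi_{\lambda_1,1}}{1-\lambda_1}=\varphi_{0,1}+\rho(\lambda_1)\varphi_{1,1}.$$
Both are positive at $p$. Since $\varphi_{a,b}$ is affine in each of $a$ and $b$, for all $s,t\in(0,1)$ we have
$$f+\rho(s)g=\frac{\varphi_{0,s}}{1-s}+\rho(\lambda_0)\frac{\varphi_{1,t}}{1-t}+\big(\rho(s)\rho(\lambda_1)-\rho(t)\rho(\lambda_0)\big)\varphi_{1,1}.\tag{4}$$

Evaluate (4) at $p$ with $(s,t)=(\kappa_0,\kappa_1)$. The left side is positive. The first two terms on the right are negative by (3), and $\varphi_{1,1}(p)>0$ by (P1). So the last coefficient is positive, which says that $\delta(K)\delta(L)>1$. Hence
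$$1/\delta(K)<\delta(L)\le\delta(K).$$
In particular $\kappa_1<\kappa_0$, and we can choose $s,t\in[\kappa_1,\kappa_0]$ with $\rho(t)/\rho(s)=\delta(L)$. For this choice the last term of (4) vanishes. Put $\theta=\rho(s)>0$.

Next we find two points $e_-,e_+\in K$ at which
$$\varphi_{0,\kappa_1}<0\quad\text{and}\quad\varphi_{1,\kappa_0}<0.\tag{5}$$

Choose a partner $L_-\in\mathcal B_0$ of $K$ that misses $\Gamma_{\kappa_0}$, and a point $e_-\in K\cap L_-$. By Lemma 8, $\varphi_{\lambda,\kappa_0}(e_-)>0$ for some $\lambda<0$. Since $\varphi_{0,\kappa_0}(e_-)<0$, it follows that $\varphi_{1,\kappa_0}(e_-)<0$. Also $\xi(e_-)<0$, so $\varphi_{0,b}(e_-)$ increases with $b$, by (2). Thus $\varphi_{0,\kappa_1}(e_-)<\varphi_{0,\kappa_0}(e_-)<0$.

Similarly, choose a partner $L_+\in\mathcal B_2$ of $K$ that misses $\Gamma_{\kappa_1}$, and a point $e_+\in K\cap L_+$. Then $\varphi_{\lambda,\kappa_1}(e_+)>0$ for some $\lambda>1$, while $\varphi_{1,\kappa_1}(e_+)<0$. Hence $\varphi_{0,\kappa_1}(e_+)<0$. Also $\xi(e_+)>1$, so $\varphi_{1,b}(e_+)$ decreases with $b$. Thus $\varphi_{1,\kappa_0}(e_+)<\varphi_{1,\kappa_1}(e_+)<0$. This proves (5).

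By (3) and (5), both $\varphi_{0,s}$ and $\varphi_{1,t}$ are negative at $e_\pm$. So (4) gives
$$f+\theta g<0\quad\text{at }e_-\text{ and at }e_+ .$$
On the other hand, (P1) gives $g(e_-)>0$ and $f(e_+)>0$.

Consider the convex set $(f,g)(K)\subset\mathbb R^2$. The image of $e_-$ has signs $(-,+)$, and the image of $e_+$ has signs $(+,-)$. The segment joining them lies in the half-plane $f+\theta g<0$, so it crosses every ray from the origin into the negative quadrant. In particular, it crosses the ray opposite to $(f(p),g(p))$. Therefore $(f,g)(K)$ contains the origin, and $K$ meets $\ell(L)$. ∎

*Proof of Theorem A.* Suppose that for every $n$ there are cross-intersecting families with $\tau(\mathcal A),\tau(\mathcal B)\ge n$. Put $\mu=\tau/n$ on their disjoint union. The standing setting applies. Since every $K$ and $L$ are partners, the pair is entangled and rich.

Apply Proposition 9, and take a member $M\in\mathcal A^*\cup\mathcal B^*$ with the least value of $\delta$. The line $\ell(M)$ meets every member of the other family. That family is large, a contradiction. ∎

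*Proof of Theorem C.* The *density* of two nonempty families is the fraction of pairs that intersect. We claim that there is a constant $c\in(0,1/4]$ with the following property:

> If $(\mathcal A,\mathcal B)$ has density $d>0$, and every line meets at most a $cd$ fraction of each family, then there are subfamilies $\mathcal A',\mathcal B'$ of relative sizes at least $c$ with density less than $d/2$.

Otherwise take a counterexample for each $c=1/n$, with $d$ depending on $n$, and put
$$\mu(\mathcal G)=\frac{|\mathcal G\cap\mathcal A|}{|\mathcal A|}+\frac{|\mathcal G\cap\mathcal B|}{|\mathcal B|}.$$
The standing setting applies. Every subpair has density at least $d/2$, so the pair is entangled.

The pair is also rich. If the partners of $K$ in $\mathcal B'$ are met by one line, there are at most $d|\mathcal B|/n$ of them. A large family of such $K$ would therefore give a subpair of density $o(d)$. The same holds with the families exchanged.

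By Proposition 9, for any partners in $\mathcal A^*\times\mathcal B^*$, one of the two meets the line assigned to the other. So there are at most $2d|\mathcal A||\mathcal B|/n$ such pairs. Thus $(\mathcal A^*,\mathcal B^*)$ has density $o(d)$, a contradiction. This proves the claim.

Suppose now that the hypothesis of the claim holds. Some line meets any given member, so $|\mathcal A|,|\mathcal B|\ge1/c$. By averaging, we may take $|\mathcal A'|=\lceil c|\mathcal A|\rceil$ and $|\mathcal B'|=\lceil c|\mathcal B|\rceil$. Their complements then also have relative size at least $c$. These subfamilies and their complements divide $\mathcal A\times\mathcal B$ into four blocks. The block $\mathcal A'\times\mathcal B'$ has relative size at least $c^2$ and density less than $d/2$. So one of the other blocks has density at least $(1+c^2/2)d$.

Pass to that block and repeat. Starting from density at least $\varepsilon$, the process stops after
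$$k\le\frac{\log(1/\varepsilon)}{\log(1+c^2/2)}$$
steps. At that point some line meets more than a $c\varepsilon$ fraction of one of the current families. This is at least a $c^{k+1}\varepsilon\ge\varepsilon^C/C$ fraction of the corresponding original family. ∎

## 8. Consequences and limits

**The hypothesis of Theorem A cannot be weakened to a density condition.** For every $\varepsilon<1$ and every $k$, the construction of [CGH] gives a family $\mathcal B$ of generic lines and a family $\mathcal A$ of convex sets with $\tau(\mathcal A)>k$, each of which meets at least $\varepsilon|\mathcal B|$ of the lines. No line meets five generic lines, so $\tau(\mathcal B)\ge|\mathcal B|/4>k/4$. Thus Theorem A fails at every density below $1$, whereas Theorem C holds at every positive density.

**Three colors.** Let $\mathcal F_1,\mathcal F_2,\mathcal F_3$ be nonempty families of convex sets in $\mathbb R^3$ such that every colorful triple has a common point. Then there are integers $k_i\ge0$ with $k_1+k_2+k_3\le3$ such that each $\mathcal F_i$ can be pierced by $O(1)$ flats of dimension $k_i$.

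Indeed, by the main theorem of [MRR], either all three families can be pierced by $O(1)$ lines, or one of them, say $\mathcal F_1$, can be pierced by $O(1)$ points. In the second case, Theorem A lets us assume that $\tau(\mathcal F_2)\le C$. By the two-color lemma of [MRR], either $\mathcal F_2$ has a common point or $\mathcal F_3$ can be pierced by three planes. This gives $(k_1,k_2,k_3)=(0,0,3)$ or $(0,1,2)$.

**Infinite families.** Theorems A and B extend to infinite families of compact convex sets. By the compactness lemma of [CGH], if such a family cannot be pierced by $k$ lines, then neither can some finite subfamily.

**Higher dimensions.** By projecting to $\mathbb R^3$, all three theorems hold in $\mathbb R^d$, $d\ge3$, with $(d-2)$-flats in place of lines. The dimension of the flats is optimal for $d=3$, as generic coplanar lines show, and for $d=4$, as generic $2$-planes show. We do not know whether every pairwise intersecting family of convex sets in $\mathbb R^d$, $d\ge5$, can be pierced by $O_d(1)$ flats of dimension $\lfloor d/2\rfloor$.
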